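\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}\ }
\newcommand{\ff}{\mathbf{f}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Dc}{D_{\mathrm{cris}}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\eo}{e_{\mathrm{ord}}}

\begin{document}

\title[The rank zero converse at nonordinary primes]{On the rank zero converse for Hilbert modular eigenforms at nonordinary primes}
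\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be a modular elliptic curve without complex multiplication over any totally real field $F$. Let $p$ be an odd prime, unramified in $F$, above which $E$ has good reduction with nonscalar Frobenius. We show that the $p^\infty$-Selmer group of $E$ is finite if and only if $L(E/F,1)\neq 0$. Supersingular primes are allowed, nothing is required of $E[p]$, and Leopoldt's conjecture is not assumed. The proof uses a finite slope family of Klingen Eisenstein series on $\mathrm{U}(2,2)$. In even degree it also treats ring class twists of Hilbert newforms of parallel weight two.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a totally real field $F$, of degree $d$ say, a prime $p$, and a cuspidal Hilbert newform $\ff$ over $F$ of parallel weight two and trivial central character. Write $\pi$ for its automorphic representation and $\rho$ for its $p$-adic Galois representation, normalized so that $\det\rho$ is the inverse of the cyclotomic character $\epsilon$. Let $K/F$ be a CM quadratic extension, and $\chi$ a ring class character of $K$. The Bloch--Kato conjecture predicts that
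\begin{equation}\label{BK}
L(\ff,\chi,1)\neq 0\iff H^1_f(K,\rho(1)\otimes\chi)=0 .
\end{equation}
The implication from left to right is the one reached by the level raising method of Bertolini--Darmon \cite{BD}, which was developed over totally real fields by Longo \cite{Lo}, Nekov\'a\v{r} \cite{Ne1} and Van Order \cite{VO}. The converse belongs to the opposite divisibility of the main conjecture, which \cite{VO} reduces in the ordinary case to the nonvanishing criterion of Howard \cite{Ho}. Our aim is to prove this converse without ordinarity. We work under the following conditions.

\begin{hypothesis}\label{hyp}~
\begin{itemize}
\item[(i)] The prime $p$ is odd, unramified in $F$, and prime to the level of $\ff$.
\item[(ii)] The form $\ff$ does not have complex multiplication.
\item[(iii)] For each $v\mid p$, the polynomial $X^2-a_v(\ff)X+q_v$ has a simple root $\alpha_v$ which is noncritical. That is, the $\alpha_v$-eigenspace of the linearized Frobenius on $\Dc(\rho|_{G_v})$ meets $\Fil^1$ trivially.
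\end{itemize}
\end{hypothesis}

\begin{theorem}\label{main}
Assume Hypothesis \ref{hyp}. Suppose that $d$ is even, that each $v\mid p$ splits in $K$, and that $\chi$ is unramified above $p$. If $L(\ff,\chi,1)=0$, then $H^1_f(K,\rho(1)\otimes\chi)\neq0$.
\end{theorem}

\head{Application to elliptic curves.} Here the condition on the degree disappears.

\begin{theorem}\label{ell}
Let $E$ be a modular elliptic curve without complex multiplication over a totally real field $F$. Let $p$ be an odd prime unramified in $F$. Suppose that at each $v\mid p$ the curve has good reduction, with $a_v(E)^2\neq 4q_v$. Then
\[ \Sel_{p^\infty}(E/F)\text{ is finite}\iff L(E/F,1)\neq0 .\]
\end{theorem}

\begin{proof}
We first check Hypothesis \ref{hyp} (iii). The roots are distinct. If one were critical, the Frobenius endomorphism of the reduction would preserve the Hodge filtration on $H^1_{\mathrm{dR}}(E/F_v)$. A multiple of it would then lift to $E$ by \cite[Theorem 3.15]{BO}, and $E$ would have complex multiplication.

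The implication $\Leftarrow$ is proved in \cite{Ne1} for all modular curves without complex multiplication. Suppose conversely that the Selmer group is finite. The $p$-parity theorem \cite{Ne2} shows that the root number is $+1$. If $d$ is odd, then \cite[Theorem B]{FH} gives a totally real quadratic extension $F'/F$, split above $p$ and at the bad primes, such that the corresponding twist of $E$ has nonzero central value. This twist has finite Selmer group, so $\Sel_{p^\infty}(E/F')$ is finite. Since $L(E/F,1)$ is a factor of $L(E/F',1)$, we may assume that $d$ is even.

The same theorem now gives a CM extension $K/F$ with the same properties, the root number of such a twist being $(-1)^d=1$. Hence $\Sel_{p^\infty}(E/K)$ is finite. Theorem \ref{main} with $\chi=1$ gives $L(E/K,1)\ne0$, so that $L(E/F,1)\neq 0$.
\end{proof}

\head{Remark on hypotheses.} The condition $a_v(E)^2\ne4q_v$ is automatic if $v$ is ordinary or has odd residue degree. It does exclude some supersingular primes of even residue degree, and our proof needs it. We do not treat the converse in rank one, nor the exact order of the Tate--Shafarevich group.

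\head{Remark on earlier work.} Over $\Q$, the converse was proved by Skinner--Urban \cite{SU2} at ordinary primes and studied by Urban \cite{Ur} in finite slope. The preprint \cite{OAI} treats elliptic curves over $\Q$ at every prime, in coranks zero and one. Over totally real fields the closest results are those of Wan. In \cite{Wan1} the form is ordinary above $p$ and satisfies residual hypotheses. The results of \cite{Wan2} apply to general unitary groups, but they assume ordinarity and, like those of \cite{SU1}, a gap in the Hodge--Tate weights that rules out weight two. Wan explains in \cite{Wan2} that the units of $F$ obstruct the method of \cite{SU1} when $F\neq\Q$.

\medskip
The strategy is the Eisenstein congruence method of \cite{Wi,SU2}, carried out over a small disc of weights $k=2+m$. Let $\boldsymbol\rho$ be the Galois representation of the Coleman family through $\ff$. We construct an Eisenstein family on $\mathrm U(2,2)$ with Galois representation $\epsilon^{-1}\oplus\epsilon^{-m}\oplus(\boldsymbol\rho\otimes\chi)$. If the central value vanishes, then its constant terms are divisible by $mZ_S(m)$, where $Z_S$ is an imprimitive $p$-adic zeta function of $F$. The order of $Z_S$ at $m=0$ is not known without Leopoldt's conjecture. However, the main conjecture of Wiles shows that extensions between the two characters can explain a congruence modulo $Z_S$ and no more. The remaining factor $m$ then forces a Selmer class.

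The main new point is to show that the Eisenstein family does not vanish at $m=0$, where its coefficients involve $p$-adic $L$-values outside the range of interpolation. We do this by finding classical weight one CM forms inside its Fourier--Jacobi coefficients.

Several tools are borrowed. The lattice construction is that of Bella\"iche--Chenevier \cite{BC1}. The interpolation of crystalline periods goes back to \cite{Ki,SU1}, and its use in Proposition \ref{etale} to \cite{Ki,BH}. Differential operators are used in \cite{Wan2} to make a $p$-adic Eisenstein series classical. The weight one projections of Section \ref{NV} resemble those of \cite{DLR}, and Lemma \ref{dense} is a simple relative of the arguments of Cornut--Vatsal \cite{CV}.

\head{Notations.} From now on we keep the assumptions of Theorem \ref{main}. We write $\A$ for the adeles of $F$, $\psi$ for the standard additive character, $\eta$ for the character of $K/F$, and $q_v$ for the residue cardinality at $v$. Put $\OO_p=\OO_F\otimes\Z_p$, with norm map $\mathbf N:\OO_p^\times\to\Z_p^\times$. Choose a set $\Sigma$ of places of $K$ with one place above each $v\mid p$. Let $\varpi\in K_p$ be $p$ at the places of $\Sigma$ and $1$ at the others. Frobenius elements are geometric, and the filtration on $\Dc(\epsilon^{-1})$ jumps at $1$. We identify $\mathbf C$ with $\overline{\Q}_p$, and let $L/\Q_p$ be a finite coefficient field, enlarged whenever necessary.

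Let $A$ be the ring of germs at $m=0$ of rigid analytic functions over $L$. It is a Henselian discrete valuation ring with uniformizer $m$ and valuation $\ord$. An object of finite type over $A$ spreads out to a disc. It can therefore be specialized at \emph{classical} $m$, by which we mean sufficiently large and sufficiently divisible positive integers. For $a\in\Z_p^\times$, the function $a^{m/2}$ is a unit of $A$.

Fix a finite set $S_0$ of finite places of $F$ prime to $p$. We require it to contain the places where $\pi$, $\chi$ or $K/\Q$ ramifies, and at least one place that is not split in $K$. The letter $S$ denotes a finite set of finite places prime to $p$ that contains $S_0$. The $p$-adic zeta function of \cite{DR} has at most a simple pole at $1$, so that
\[ Z_S(m)=\zeta_{F,p}(1-m)\prod_{v\in S}(1-q_v^{-m})\]
is a nonzero element of $A$.

\section{Automorphic forms}

\head{Hermitian modular forms.} Let $G_n$ be the unitary group over $F$ of the matrix $J_n=\left(\begin{smallmatrix}0&1_n\\-1_n&0\end{smallmatrix}\right)$. Put $\mm(a)=\mathrm{diag}(a,a^{*-1})$ and $\nn(b)=\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$. A form of even weight $k$ is a holomorphic automorphic form with factor of automorphy $\det(g)^{-k/2}j(g,z)^k$ at each real place. The level at $p$ is the Siegel parahoric. For $u\in\GL_n(K_p)$ and $g\in G_n(\A^{p\infty})$, we write the $T$-th Fourier coefficient at $\mm(u)g$ as
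\[ |\det u|_K^{k/2}\,e^{-2\pi\mathrm{Tr}\,T}\,a(T,u,g).\]
It vanishes unless $T\ge0$ and $u^*Tu$ is integral. For $\gamma\in\GL_n(K)$, the coefficients $a(\gamma^*T\gamma,u,g)$ and $a(T,\gamma u,\mm(\gamma)g)$ differ by the $k/2$-th power of an element of $\Z_p^\times$.

For a place $w\mid p$ of $K$, let $U_{w,i}$ be the Hecke operator that replaces $a(T,u,g)$, for $u^*Tu$ integral, by $\sum a(T,u',g)$. The sum runs over the sublattices $u'\OO_{K,p}^n\subset u\OO_{K,p}^n$ with quotient $(\OO_K/w)^i$. Put $U=\prod_{w\in\Sigma}U_{w,n}$.

\head{Hilbert modular forms.} Our forms on $\GL_2$ have parallel weight $l$ and central character $\eta^l$, and are fixed by $\nn(\OO_p)$. Put $\dd(y)=\mathrm{diag}(y,1)$. For $y\in F_p^\times$, write the $t$-th coefficient at $\dd(y)g$ as $|y|^{l/2}e^{-2\pi\mathrm{Tr}\,t}a(t,y,g)$. The usual operators $U=\prod U_v$ and $V=\prod V_v$ replace $y$ by $py$ and $y/p$ respectively, and
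\begin{equation}\label{UV} U(VH\cdot H')=H\cdot UH'.\end{equation}
For a Hecke character $\xi$ of $K$ trivial on $\A^\times$, let $\Theta(\xi)$ denote its automorphic induction, or the space of holomorphic forms in it. Thus $\Theta(1)$ consists of Eisenstein series of weight one, and $L(\ff,\xi,1)=L(\frac12,\pi\times\Theta(\xi))$.

The group $\widetilde G=\{(g,t)\in\GL_2\times K^\times:\det g=t\bar t\}$ maps onto $G_1$ by $(g,t)\mapsto t^{-1}g$. Given a form $H$ on $\widetilde G$ and a ring class character $\xi$, put
\[H^\xi(g)=\int_{K^1\backslash\A_K^1}H(g,tz)\,\xi^{-1}(tz)\,dz\qquad(\det g=t\bar t).\]
We extend this by left $\GL_2(F)$-invariance, and then by zero, to a Hilbert modular form supported on $\eta\circ\det=1$. For $H$ on $G_1$ and $w\mid v\mid p$ we have
\begin{equation}\label{Uchi}(U_{\bar w,1}H)^\chi=\chi(w)\,U_vH^\chi.\end{equation}

Let $\beta$ be a totally positive Hermitian matrix of size $r$, and $\phi$ a Schwartz function on $\A_{K,f}^r$. The Weil representation, with $t$ acting as a scalar similitude, gives a theta series $\theta_\beta(\phi)=\sum\phi(x)q^{x^*\beta x}$ of weight $r$ on $\widetilde G$. For $r=1$, the forms $\theta_\beta(\phi)^\xi$ span the part of $\Theta(\xi)$ supported on $\eta\circ\det=1$; cf.\ \cite[\S\S1, 12]{JL}. At unramified places, the spherical vector comes from the characteristic function of a self-dual lattice.

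\head{Rankin--Selberg integrals.} We use \cite{Ja} in the following form. Consider the integral of a cusp form against the product of a second form and an Eisenstein series of weight one or two, the first two being tempered. It is the partial Rankin--Selberg $L$-value, at $\frac12$ or $1$ respectively, times finitely many local zeta integrals. Each local integral converges and defines a nonzero trilinear form. The archimedean ones are nonzero on holomorphic vectors whose weights add up.

\head{Overconvergent families.}

\begin{proposition}\label{fam}
Consider forms on $G_2$ or $\GL_2$ of a fixed tame level. Fix $h\geq0$ and an integer $l$, with $l=2$ for $G_2$. Overconvergent families of weight $l+m$ have a slope decomposition for $U$ that is compatible with specialization. The part $\mathcal M$ of slope at most $h$ is finite free over $A$, as is its cuspidal submodule $\mathcal S$. Moreover:
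\begin{itemize}
\item[(i)] A family is divisible by $m^e$ if all its coefficients are. An element of $\mathcal M$ lies in $\mathcal S+m^e\mathcal M$ if all its coefficients with $\det T=0$ are divisible by $m^e$.
\item[(ii)] At classical $m$, the fibre of $\mathcal M$ is the space of classical forms of parahoric level at $p$ and slope at most $h$.
\item[(iii)] Suppose that such a form is given for each classical $m$, and that each coefficient is interpolated by an element of $A\otimes_L\overline\Q_p$. Then these forms are the specializations of an element of $\mathcal M$.
\end{itemize}
\end{proposition}

\begin{proof}
This is Coleman's construction \cite{Co}, carried out for Hilbert forms in \cite{KL}. We recall why it applies. Taking invariants under a finite group reduces us to a union of components of PEL Shimura varieties with good reduction and dense ordinary locus. On the minimal compactification, a power of the Hasse invariant lifts to a form $\mathrm{Ha}$, of weight $k_0$ say. The loci $|\mathrm{Ha}|\geq r$ are affinoid. A family is an expression $\mathrm{Ha}^{m/k_0}\sum m^jH_j$, convergent on a disc, where the $H_j$ are forms of weight $l$ on such a locus. The Hecke operators act by means of the canonical subgroup, and $U$ is compact. This gives the slope decomposition.

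Each boundary stratum is a smaller Shimura variety with a zero-dimensional cusp in its closure. So the $q$-expansion principle, applied to the $H_j$ and to their boundary values, gives (i). Part (ii) is the classicality theorem of \cite{BPS}. For (iii), use finitely many coefficients to solve for an element of $\mathcal M[1/m]$, which by (ii) specializes to the given forms. All its coefficients are then the given germs, and so it has no pole by (i).
\end{proof}

Classical Hilbert forms with deeper level at $p$ are also overconvergent. On overconvergent Hilbert forms of fixed weight and level, $U^{j!}$ converges to the ordinary projector $\eo$ in the Banach topology, by compactness of $U$.

\section{Galois representations}

\head{Crystalline periods.} Let $w\mid p$ be a place of $F$ or $K$ of residue degree $n_w$, and put $\varphi_w=\varphi^{n_w}$. Let $\T$ be a finite $A$-algebra, and let $Q\in\T[X]$ be monic with invertible constant term. For a $\T[G_w]$-module $W$ of finite dimension over $L$, put
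\[\F^i(W)=\Fil^i\Dc(W)\cap\ker Q(\varphi_w)\qquad(i=0,1).\]
These functors are left exact. Consequently, if $\dim\F^i(W)$ equals the sum of the corresponding dimensions for the Jordan--H\"older factors of $W$, then $\F^i$ is exact on the subquotients of $W$.

\begin{lemma}\label{per}
Let $M$ be a continuous $\T[G_w]$-module that is finite free over $A$. Suppose that its classical fibres $M_m$ are crystalline with nonnegative jumps, and that $\dim\F^i(M_m)=c_i$ for $i=0,1$. Then $\dim\F^i(M/m^e)\geq c_ie$ for all $e\ge 1$.
\end{lemma}

\begin{proof}
Work on a small disc, and let $D$ be the $(\varphi,\Gamma)$-module of $M$ over the relative Robba ring. Let $P$ be the kernel of $Q(\varphi_w)$ on $D^\Gamma$. It is the $H^0$ of the $(\varphi,\Gamma)$-module $\mathrm{Hom}_\T(\T[X]/Q(X^{n_w}),D)$, where $\varphi$ acts on the source by $X$. By \cite[Theorems 4.4.3 and 4.4.5]{KPX}, this cohomology is computed by a perfect complex in degrees $[0,2]$ that commutes with base change. Hence $P$ is free of rank $c_0$, and its classical fibres are the spaces $\F^0(M_m)$. Moreover, $P/m^e$ injects into $(D/m^e)^\Gamma\subset\Dc(M/m^e)$.

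For $j$ large, localization at the $j$-th cyclotomic layer maps $P$ to the Sen module of $M$, which is torsion free over $A$. So the kernel $P^1$ is a direct summand of $P$. After any specialization, localization sends $x$ to $\varphi^{-j}x\in\Fil^0$, and the image in the Sen module vanishes exactly when $\varphi^{-j}x\in\Fil^1$. Thus $P^1$ has rank $c_1$, and $\varphi^{-j}$ embeds $P/m^e$ and $P^1/m^e$ in $\F^0(M/m^e)$ and $\F^1(M/m^e)$ respectively.
\end{proof}

\head{The family through $\ff$.} The slope of $\alpha_v$ may be too large for the usual numerical criterion, so we prove the following.

\begin{proposition}\label{etale}
Consider the $A$-algebra generated by the good Hecke operators and the $U_v$ on Hilbert families of weight $2+m$, of bounded slope and any tame level. Its local factor $\T$ at $(\ff,(\alpha_v))$, if nonzero, is equal to $A$.
\end{proposition}

\begin{proof}
At classical $m$ the forms that occur are cuspidal and old at $p$, with Hecke roots of different slopes. Hence $\T$ is reduced. Since $\rho$ is irreducible, $\T$ carries a deformation $M=\T^2$ of $\rho$ with determinant $\epsilon^{-1-m}$. Take $Q=X-U_v$. Lemma \ref{per} applies with $c_0=n_v\,\mathrm{rk}_A\T$, and $\dim\F^0(\rho)=n_v$ because $\alpha_v$ is simple. So $\F^0$ is exact on the subquotients of $M/m$.

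Suppose there is a surjection $\T/m\to L[x]/x^2$, and let $\tilde\rho$ be the resulting deformation. Then $\F^0(\tilde\rho)$ is free of rank one over $F_v\otimes L[x]/x^2$. It generates a crystalline $(\varphi,\Gamma)$-submodule of rank one with jump $0$, which is saturated by noncriticality. As $\det\tilde\rho=\epsilon^{-1}$, the quotient is crystalline with jump $1$. Since $H^1(G_v,\Fil^1B_{\mathrm{dR}})=0$, it follows that $\tilde\rho$ is de Rham at $v$.

All local components of $\pi$ are generic, so $\tilde\rho$ defines a class in $H^1_f(F,\mathrm{ad}\,\rho)$. This group is zero for non-CM forms by \cite[Theorem B]{NT}. Hence $\tilde\rho$ is trivial, and so the Hecke operators and the $U_v$ all map into $L$. This contradicts surjectivity. Therefore $\T/m=L$ and $\T=A$.
\end{proof}

We write $\boldsymbol\rho$ and $\boldsymbol\alpha_v$ for the resulting deformations over $A$, and $\pr$ for the projector onto this local factor. The projector commutes with $U$ and with $\GL_2(\A^{p\infty})$. On classical forms of weight two, it is the projection to $\pi$ followed by the projection to the $\alpha_v$-eigenspaces of the $U_v$.

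\head{Cusp forms on $G_2$.} We use the following consequence of the endoscopic classification of Mok \cite{Mok}, together with \cite[Theorem 2.1.1]{BLGGT} and \cite{BC2}. Fix a complex conjugation $c\in G_F$.

\begin{theorem}\label{gal}
Let $\sigma$ be a cuspidal representation of $G_2(\A)$ containing a form of large even weight $k$, unramified outside $S$ and $p$. There is a semisimple representation $r:G_K\to\GL_4(\overline\Q_p)$, unramified outside $S$ and $p$, with $r^c\cong r^\vee\epsilon^{1-k}$ and the following properties.
\begin{itemize}
\item[(i)] Let $w$ be a place split over $F$ at which $\sigma$ is unramified, with Satake parameters $t_i$ on $\GL_4(K_w)$. If $w\nmid p$, then Frobenius has eigenvalues $q_w^{(k-1)/2}t_i$. If $w\mid p$, then $r$ is crystalline with these eigenvalues for $\varphi_w$, and with jumps $0,1,k-2,k-1$ at each embedding.
\item[(ii)] Each irreducible constituent $r'$ with $r'^c\cong r'^\vee\epsilon^{1-k}$ carries a nondegenerate \emph{symmetric} pairing such that $\langle gx,cgc\,y\rangle=\epsilon^{1-k}(g)\langle x,y\rangle$.
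\end{itemize}
\end{theorem}

Let $\mathcal S$ be as in Proposition \ref{fam} for $G_2$, with tame level maximal outside $S$. Consider the $A$-algebra generated on $\mathcal S$ by the $U_{w,i}$ and by the Hecke operators at the split places outside $S$ and $p$. From now on, $\T$ denotes a local factor of this algebra. We define $\F^i$ at $w$ using
\[Q_w=X^2-U_{w,1}X+q_wU_{w,2}.\]
The constant term is invertible, since $U$ is invertible and $U_{\bar w,2}$ differs from $U_{w,2}$ by a central element.

\begin{lemma}\label{hecke}
The algebra $\T$ is reduced, and carries a continuous pseudocharacter interpolating the representations $r$ at its classical points. Each such $r$ is crystalline at every $w\mid p$, with $\dim\F^0(r)=2n_w$ and $\dim\F^1(r)=n_w$.
\end{lemma}

\begin{proof}
The parahoric fixed vectors of $\sigma_v$ are the spherical vectors in its Jacquet module for $\GL_2\times\GL_2$. Multiply the Satake parameters by $q_w^{(k-1)/2}$. Those of the first factor are then the roots of $Q_w$. Those of the second are the numbers $q_w^{k-1}/x$, for $x$ a root of $Q_{\bar w}$. The roots of $Q_w$ and $Q_{\bar w}$ have bounded valuation, so for large $k$ the two pairs are disjoint and unlinked. Thus $\sigma_v$ is irreducibly induced and unramified, and its generalized eigenspace is a line. So $\T$ acts semisimply at classical $m$, and is reduced. The pseudocharacter is obtained by interpolation, as in \cite[\S7.5]{BC1}.

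Finally, $\ker Q_w(\varphi_w)$ is a $\varphi$-submodule of rank two and of bounded slope. By weak admissibility, its jumps at each embedding must be $0$ and $1$.
\end{proof}

\section{Selmer groups}

The next lemma counts the extensions between the two Eisenstein characters.

\begin{lemma}\label{iw}
Let $e\geq1$. The classes in $H^1(F,(A/m^e)(\epsilon^{1-m}))$ that are unramified outside $S$ and locally trivial above $p$ form an $A$-module of length at most $\ord Z_S$.
\end{lemma}

\begin{proof}
Put $F_\infty=F(\mu_{p^\infty})$ and $\mathcal G=\mathrm{Gal}(F_\infty/F)$. Let $X_S$ be the Galois group of the maximal abelian pro-$p$ extension of $F_\infty$ unramified outside $S$, and $X$ its unramified quotient. Restriction embeds our module in $\mathrm{Hom}_{\mathcal G}(X_S,(A/m^e)(\epsilon^{1-m}))$. So it suffices to bound the length of $X_S$ at the height one prime of $\Z_p[[\mathcal G]]$ defined by $\epsilon$.

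At each finite layer, the minus part of the $p$-completed units is the group of $p$-power roots of unity. Class field theory therefore gives an exact sequence
\[0\to\Z_p(1)\to\Big(\bigoplus_{v\in S}\mathrm{Ind}_{\mathcal G_v}^{\mathcal G}\Z_p(1)\Big)^-\to X_S^-\to X^-\to0,\]
where the decomposition groups $\mathcal G_v$ are open. By the main conjecture \cite[Theorem 1.2]{Wi} for the Teichm\"uller character, $X^-$ has length $\ord(m\,\zeta_{F,p}(1-m))$ at $\epsilon$. Hence the length of $X_S^-$ is $|S|-1+\ord(m\,\zeta_{F,p}(1-m))=\ord Z_S$.
\end{proof}

\section{The Eisenstein congruence argument}

We first state the congruence to be constructed in Sections \ref{EF} and \ref{NV}, and deduce Theorem \ref{main} from it.

\begin{theorem}\label{cong}
Suppose that $L(\ff,\chi,1)=0$. For suitable $S$ and $\T$, there is an $A$-algebra homomorphism $\T\to A/m^e$ with $e=1+\ord Z_S$ that takes the pseudocharacter and the polynomials $Q_w$, for $w\mid v\mid p$, to
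\begin{equation}\label{eis}
\epsilon^{-1}+\epsilon^{-m}+\mathrm{tr}(\boldsymbol\rho\otimes\chi)\qquad\text{and}\qquad (X-q_w)(X-\chi(w)\boldsymbol\alpha_v).
\end{equation}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $L(\ff,\chi,1)=0$ but $H^1_f(K,\rho(1)\otimes\chi)=0$. Let $I$ be the kernel of the homomorphism above, $\mathfrak m$ the maximal ideal of $\T$, and $\mathbb K$ the total ring of fractions of $\T$. The residual constituents $\epsilon^{-1}$, $1$, $\rho\otimes\chi$ are distinct and absolutely irreducible. We number them $1,2,3$.

By \cite[Theorem 1.4.4, Proposition 1.5.1]{BC1}, the pseudocharacter comes from a semisimple representation on $\mathbb K^4$. The image $R$ of $\T[G_K]$ consists of the block matrices with entries in certain fractional ideals $A_{ij}$. Here $A_{ii}=\T$ and $A_{ij}A_{ji}\subset I$ for $i\ne j$, and modulo $I$ the diagonal blocks are the three terms of \eqref{eis}. Let $M=\T\oplus A_{21}\oplus A_{31}^2$ be the first column.

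\emph{Step 1: for each $w\mid p$ and $j\geq1$, the functor $\F^1$ is exact on the subquotients of $M/m^j$.} Add to $M$ an $R$-stable lattice in a stable complement of $\mathbb KM$, to get a lattice $M'$ in $\mathbb K^4$. Each of the three constituents occurs $\mathrm{rk}_A\T$ times in $M'/m$. On these constituents, $\F^1$ has dimension $n_w$, $0$ and $0$. The last equality uses Hypothesis \ref{hyp} (iii), and the fact that both Hecke roots have absolute value $q_w^{1/2}$. Lemmas \ref{per} and \ref{hecke} give $\dim\F^1(M'/m^j)\geq jn_w\mathrm{rk}_A\T$, which is the largest possible value.

\emph{Step 2: $A_{31}=A_{32}A_{21}$.} Otherwise, choose a nonzero $\T$-linear map $\lambda:A_{31}\to \T/\mathfrak m$ that kills $A_{32}A_{21}$. The quotient of $M$ by $\mathfrak m\oplus A_{21}\oplus(\ker\lambda)^2$ is a nonsplit extension of $\epsilon^{-1}$ by $\rho\otimes\chi$. By Step 1 its $\Dc$ surjects onto that of $\epsilon^{-1}$, so it is crystalline at each $w\mid p$. At the other finite places, the local $H^1$ of $\rho(1)\otimes\chi$ vanishes by purity. This gives a nonzero Selmer class, contrary to assumption.

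\emph{Step 3: $A_{21}$ is a faithful $\T$-module.} Suppose that it vanishes on a component of $\T$. Then so does $A_{31}$, and the image of $M$ on that component is a character $\kappa$ deforming $\epsilon^{-1}$. By Step 1, $\kappa\epsilon$ is crystalline with jumps $0$ modulo every power of $m$. It is thus unramified above $p$, and so has finite order. At a classical point of the component, $\sigma$ then has a Satake parameter of absolute value $q_w^{(3-k)/2}$. For $k>6$, this is impossible in a unitary representation of $\GL_4$.

\emph{Step 4: the sign.} The map $\tau(g)=\epsilon^{-1-m}(g)\,cg^{-1}c$ preserves the pseudocharacter, and so defines an anti-involution of $R$. By \cite[\S1.8]{BC1} we may assume that it exchanges the first two diagonal idempotents $e_1$ and $e_2$. It then acts on $A_{21}=e_2Re_1$, by a sign on each component of $\T$.

We compute this sign at a general classical point. By Step 3, $e_1$ and $e_2$ lie in the same simple factor of the specialized algebra. On this factor, $\tau$ is the adjoint for the pairing of Theorem \ref{gal} (ii). If $x_0$ spans the image of $e_2$, then $e_2Re_1$ is spanned by the map $x\mapsto\langle x,x_0\rangle x_0$. This map is self-adjoint, because the pairing is symmetric. So $\tau$ is the identity on $A_{21}$.

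\emph{Step 5: conclusion.} Put $B=A_{21}/IA_{21}$. Step 2 gives $A_{23}A_{31}\subset IA_{21}$, so $b(g)=\epsilon(g)g_{21}$ is a cocycle with values in $B(\epsilon^{1-m})$. It describes the extension $W(1)$ of $A/m^e$ by $B(\epsilon^{1-m})$, where
\[W=M/(I\oplus IA_{21}\oplus A_{31}^2).\]
Since $Q_w(1)$ is a unit, the kernel of $Q_w(\varphi_w)$ on $\Dc(W)$ injects into $\Dc((A/m^e)(-1))$. By Step 1, its subspace $\F^1(W)$ surjects onto the same space. Hence $1\in A/m^e$ lifts to $\Fil^0\Dc(W(1))^{\varphi=1}=W(1)^{G_w}$. That is, $b$ is locally trivial above $p$.

By Step 4 we have $\tau(g)_{21}=g_{21}$, which says that $b(cgc)=-b(g)$. As $\epsilon^{1-m}(c)=-1$, the class of $b$ descends to $F$. Thus $\lambda\mapsto[\lambda\circ b]$ maps $\mathrm{Hom}_A(B,A/m^e)$ to the module of Lemma \ref{iw}. This map is injective. Indeed, if $\lambda\circ b$ is a coboundary, then $\lambda(x_{21})$ is a fixed multiple of $x_{22}-x_{11}$ for all $x\in R$, which forces $\lambda=0$.

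By Step 3 the Fitting ideal of $A_{21}$ over $\T$ is zero. Hence that of $B$ over $A/m^e$ is zero, and $B$ has length at least $e$. Lemma \ref{iw} now gives $e\leq\ord Z_S=e-1$, a contradiction.
\end{proof}

\section{Construction of the Eisenstein family}\label{EF}

\head{Siegel Eisenstein series.} Put $k=2+m$ and let $n\in\{2,3\}$. A section at $v$ is a smooth function on $G_n(F_v)$ with $\Phi(\mm(a)\nn(b)g)=|\det a|_K^{k/2}\Phi(g)$. For nonsingular $T$, put
\[W_T(\Phi)=|\det T|_v^{n-k}\int\Phi(J_n\nn(b))\,\psi(-\mathrm{tr}\,Tb)\,db .\]
For $v\nmid p\infty$, call a section \emph{analytic} if its restriction to a maximal compact subgroup takes values in $A$. Translates of analytic sections are analytic. Their coefficients $W_T$ lie in $A$, since the integral stabilizes \cite{Ka}.

We take arbitrary analytic sections at $S$, and the following \emph{standard} sections elsewhere.
\begin{itemize}
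\item For $v\nmid p\infty$, take the spherical section with value $\prod_{i=0}^{n-1}L_v(k-i,\eta^i)$ at $1$. The $W_T$ of its translates are Laurent polynomials in $q_v^{k/2}$, and $W_T(\Phi)=1$ for unimodular $T$ \cite[\S13]{Sh}.
\item For $v\mid\infty$, take the section of weight $k$ with $W_T(\Phi)=e^{-2\pi\mathrm{tr}\,T}$ for $T>0$ \cite[\S18]{Sh}.
\item For $v\mid p$, take a parahoric section for which $W_T(\Phi)$ is $1$ if $T$ is integral, and $0$ otherwise.
\end{itemize}
To obtain the last one, start in the induced representation with parameter $2n-k$. Take the section supported on the big cell whose value at $J_n\nn(b)$ is the characteristic function of the integral $b$. For large $k$ the two induced representations are irreducible and isomorphic. By uniqueness of the Whittaker functional \cite{Ka}, an isomorphism multiplies the integral above by a constant times $|\det T|_v^{k-n}$. So a multiple of the image of this section has the required property.

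For classical $m$, let $\E_n$ be the resulting Eisenstein series. It converges and is holomorphic. For $T>0$ and $u^*Tu$ integral we have
\begin{equation}\label{coef} a(T,u,g)=\prod_{v\nmid p\infty}W_T(g_v\Phi_v),\end{equation}
which is interpolated by an element of $A$.

The same recipe, with $n=1$ and weight $l$ in place of $k$, applies to $\GL_2$. Here the sections transform under $\mathrm{diag}(a,b)$ by $\eta^l(b)|a/b|^{l/2}$, and the spherical value is $L_v(l,\eta^l)$. We obtain Hilbert Eisenstein series $E_l^S(\Psi)$, where $\Psi$ is an analytic section at $S$.

\begin{lemma}\label{hil}
In weight $l=m$, the product over $v\notin S$ of the values at $1$ of the standard sections is $Z_S$ times a unit of $A$. The series $E^S_m(\Psi)$ and $E^S_{1+m}(\Psi)$ are $U$-invariant overconvergent families. The value of the latter at $m=0$ lies in $\Theta(1)$.
\end{lemma}

\begin{proof}
The standard section at $v\mid p$ is $1-q_v^{l-1}V_v$ applied to the spherical one. So the product in weight $l$ is a nonzero constant times
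\[\big(\Gamma(l)(2\pi i)^{-l}\big)^d\,L^S(l,\eta^l)\prod_{v\mid p}(1-q_v^{l-1}).\]
By the functional equation, this is a unit times the $p$-adic $L$-function at $1-l$, times the inverse Euler factors at $S$. This proves the first claim, and shows that the constant terms lie in $A$. Proposition \ref{fam} (iii) gives the second claim.

At $l=1$, the nonconstant coefficients are those of $\prod_{v\mid p}(1-V_v)$ applied to Hecke's Eisenstein series of weight one. The constant terms of both expansions vanish, because $\eta$ is trivial above $p$.
\end{proof}

\head{Fourier--Jacobi coefficients.} Restrict $\E_n$ to $G_{n-1}\times G_1$. Let $\E_n[\beta,u,g]$ be the form on $G_1$ obtained by taking the coefficient $a(\beta,u,g)$ in the first variable.

\begin{lemma}\label{FJ}
Let $\beta>0$, with $u^*\beta u$ integral. Choose $j$ so large that $\beta$ is integral on the lattice $\mathcal L=\varpi^j\{x\in K_p^{n-1}:u^*\beta x\text{ is integral}\}$. Then
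\begin{equation}\label{fj}
\E_n[\beta,u,g]=U^j\sum_i\theta_\beta(\phi_i\otimes1_{\mathcal L})\,E^{S'}_{k-n+1}(\Psi_i)
\end{equation}
for some $S'\supset S$ and finitely many $\phi_i$ independent of $m$. If $n=2$, then the $\Psi_i$ are analytic. If $n=3$, then they become analytic after multiplication by a power of $m$.

Conversely, let $n=3$, and suppose that outside $S$ the function $\phi$ is the characteristic function of a self-dual lattice. For any $\Psi$, we can choose $\Phi$ and $g$ so that $S'=S$, the $\Psi_i$ are analytic, and $\sum\phi_i\otimes\Psi_i=\phi\otimes\Psi$ at $m=0$.
\end{lemma}

\begin{proof}
We make Ikeda's description \cite{Ik} explicit. Let $\mathcal H$ be the unipotent radical of the parabolic with Levi factor $\GL_{n-1}\times G_1$. For a local section $\Phi$, define a function on $\mathcal H\rtimes G_1$ by
\[R\Phi(x)=W_\beta((x\Phi)|_{G_{n-1}}).\]
By its equivariance properties, it has the form
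\[R\Phi(hg_1)=\sum_i(\omega_\beta(hg_1)\phi_i)(0)\,\Psi_i(g_1),\]
where $\omega_\beta$ is the Weil representation and the $\Psi_i$ are sections of weight $k-n+1$. Only the open orbit of the Jacobi group contributes to the $\beta$-th coefficient. Unfolding the sum over this orbit expresses the coefficient as the corresponding sum of products of theta series and Eisenstein series. Integrating over the remaining entries of $b$ gives the local identity
\begin{equation}\label{loc}
W_T(\Phi)=\gamma_v\sum_i\phi_i(x)W_r(\Psi_i),\qquad T=\begin{pmatrix}\beta&\beta x\\x^*\beta&x^*\beta x+r\end{pmatrix},\quad r\neq0.
\end{equation}
Here $\gamma_v$ is a Weil index, independent of $k$ and equal to $1$ at split places.

The map $R$ takes analytic sections to analytic ones. It is surjective for each value of $k$, as one sees from sections supported on the open orbit. Let $v\notin S$ be finite and prime to $p$, and let $\beta$ be unimodular at $v$. Then $R$ takes the standard section to the product of the characteristic function of $\OO_{K,v}^{n-1}$ and the standard section. Indeed, the image is fixed by the integral Jacobi group, and its value at $1$ is known. The case of any self-dual lattice follows by taking $g_v=\mm(a)$. At the finitely many remaining places outside $S$ and prime to $p\infty$, the Euler factors in the standard section are units of $A$, except for $L_v(k-2,1)$ when $n=3$.

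At the real places, \eqref{loc} identifies the image with the Gaussian times the standard section. At $p$, we apply \eqref{loc} to $|\det u|_K^{-k/2}\mm(u)\Phi$. The left side is then the characteristic function of the conditions that $u^*\beta x$ and $x^*\beta x+r$ be integral. The same function is obtained by applying $U^j$ to the product of $1_{\mathcal L}$ and the standard section. A section of large weight is determined by its Kirillov function, so \eqref{fj} follows.
\end{proof}

\begin{lemma}\label{sing}
Let $u$ be block upper triangular, with lower right block $u'$ of size two, and fix $g$. For $T=\mathrm{diag}(0,T')$ we have
\[a(\E_3;T,u,g)=Z_S\cdot a(\E_2;T',u',1).\]
Here $\E_2$ is independent of $T'$, and is formed with analytic sections at some $S'\supset S$.
\end{lemma}

\begin{proof}
The Siegel operator takes a convergent holomorphic Eisenstein series to the Eisenstein series of the restricted section. Restrict a standard section from $G_3$ to $G_2$. The result has the Whittaker coefficients of the standard section on $G_2$, multiplied by the value at $1$ of the standard section of weight $m$ on $\GL_2$. This follows from the formulas for $R\Phi(1)$ in the last proof, up to a constant at the real places. A holomorphic form of large weight is determined by its nonsingular coefficients, so Lemma \ref{hil} gives the result.
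\end{proof}

\head{The Klingen family.} Let $\lambda$ be an $A$-linear form on the image of $\pr$ at the relevant tame level. For classical $m$, put
\[\mathcal K_m(g)=\lambda\big(\pr(\E_3(g,\cdot)^\chi)\big),\qquad g\in G_2(\A).\]

\begin{proposition}\label{kling}
The $\mathcal K_m$ are the specializations of a family $\mathcal K\in\mathcal M$, which is an eigenform with the eigenvalues \eqref{eis}. If $L(\ff,\chi,1)=0$, then $\mathcal K\in\mathcal S+mZ_S\mathcal M$.
\end{proposition}

\begin{proof}
At classical $m$, the functional $H\mapsto\lambda(\pr H^\chi)$ is the Petersson product with a cusp form. By the pullback formula \cite[\S22]{Sh}, \cite[\S11]{SU2}, $\mathcal K_m$ is a Klingen Eisenstein series. At a split place $w$ it is induced from $|\cdot|^{(k-3)/2}$, $\pi_m\otimes\chi_w$ and $|\cdot|^{(3-k)/2}$, where $\pi_m$ is the member of the family through $\pi$. This gives the eigenvalues away from $p$.

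By \eqref{coef}, applying $U_{w,2}$ to the first variable of $\E_3$ has the same effect on nonsingular coefficients as applying $U_{\bar w,1}$ to the second. Indeed, both operators keep the diagonal blocks integral and allow the same denominator in the off-diagonal block. So the two resulting forms agree, and \eqref{Uchi} gives $U_{w,2}\mathcal K_m=\chi(w)\boldsymbol\alpha_v\mathcal K_m$. For large $k$, this eigenvalue occurs just once in the induced representation, namely for the pair of parameters $\{q_w,\chi(w)\boldsymbol\alpha_v\}$. This determines $Q_w$, and shows that the slope is bounded.

We now interpolate the coefficients $\lambda(\pr\E_3[\beta,u,g]^\chi)$. Suppose first that $\beta>0$. By Lemmas \ref{hil} and \ref{FJ}, $\E_3[\beta,u,g]^\chi$ is an overconvergent family divided by a power of $m$. Its coefficients lie in $A$ by \eqref{coef} and Lemma \ref{sing}. So it has no pole, by Proposition \ref{fam} (i).

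If $\beta$ has rank one, we may assume that $\beta=\mathrm{diag}(0,\beta')$ and that $u$ is triangular. By Lemma \ref{sing}, the coefficient is
\[Z_S\cdot\lambda\big(\pr\E_2[\beta',u',1]^\chi\big).\]
By Lemmas \ref{hil} and \ref{FJ}, $\E_2[\beta',u',1]^\chi$ is an overconvergent family. Its value at $m=0$ is obtained by applying $U^j$ to a sum of products of a form in $\Theta(\chi)$ and an Eisenstein series in $\Theta(1)$. The projection of such a product to $\pi$ is given by Rankin--Selberg integrals, which are multiples of $L(\ff,\chi,1)$. If this value is zero, the coefficient is therefore divisible by $mZ_S$.

If $\beta=0$, then $\E_3[\beta,u,g]$ is an Eisenstein series and the coefficient vanishes. The result now follows from Proposition \ref{fam} (iii) and (i).
\end{proof}

\section{Nonvanishing}\label{NV}

\begin{proposition}\label{nv}
For suitable $S$, $\Phi$ and $(\beta,u,g)$ with $\beta>0$, the family $\pr\E_3[\beta,u,g]^\chi$ is nonzero at $m=0$.
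\end{proposition}

This implies Theorem \ref{cong}. Indeed, we can then choose $\lambda$ so that $\mathcal K\notin m\mathcal M$. By Proposition \ref{kling}, $\mathcal K$ is congruent modulo $mZ_S$ to a cuspidal family not divisible by $m$. The cuspidal Hecke algebra acts on this congruence class through the required homomorphism.

\head{Reduction to weight one.} Write $E_0(\Psi)$ for the value of $E_m^S(\Psi)$ at $m=0$. Let $h$ and $h'$ denote vectors in the prime-to-$p$ parts of $\Theta(1)$ and $\Theta(\chi)$ respectively, both spherical outside $S$. For a locally constant function $\nu$ on $\OO_p^\times$, let $h_\nu$ and $h'_\nu$ be the corresponding forms whose Kirillov function at $p$ is $\nu$, extended by zero.

\begin{lemma}\label{red}
Suppose that Proposition \ref{nv} fails for a given $S$. Then, for all $h,h',\Psi$ and all characters $\nu$ of finite order,
\[\pr\big(h_{\nu^{-1}}\cdot\eo(h'_\nu E_0(\Psi))\big)=0.\]
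\end{lemma}

\begin{proof}
The operator $U$ is invertible on the image of $\pr$. So Lemma \ref{FJ} gives
\begin{equation}\label{van}\pr\big(\theta_\beta(\phi\otimes\phi_p)^\chi E_0(\Psi)\big)=0\end{equation}
whenever $\phi$ is as in the second part of that lemma and $\phi_p$ is the characteristic function of an integral lattice.

Any Schwartz function $\phi_p$ on $K_p^2$ that is invariant under the scalars $\OO_{K,p}^\times$ is a linear combination of characteristic functions of lattices. These lattices become integral after scaling by a power of $\varpi$. Since $E_0(\Psi)$ is $U$-invariant, \eqref{UV} lets us undo the scaling. So \eqref{van} holds for every such $\phi_p$ that is supported on vectors of integral length.

Take $\beta$ diagonal, and take the Schwartz function to be a product of two functions. Average the first of them over $K^1\backslash\A_K^1$. Then $\theta_\beta(\cdot)^\chi$ becomes a product $\theta_{\beta_1}(\cdot)^1\,\theta_{\beta_2}(\cdot)^\chi$. It follows that
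\[\pr\big(V^jh_{\nu^{-1}}\cdot h'_\nu\cdot E_0(\Psi)\big)=0\qquad(j\geq0)\]
when the first two factors are supported on $\eta\circ\det=1$. Here we may average $\phi_p$ over $\OO_{K,p}^\times$, because the product of these two factors is fixed by $\dd(\OO_p^\times)$. Translation at a nonsplit place of $S$ gives the same vanishing when both are supported on $\eta\circ\det=-1$. Mixed products are zero. Finally, apply $U^j$, use \eqref{UV}, and let $j$ tend to infinity through the factorials.
\end{proof}

\head{Auxiliary characters.} For $\mathfrak c$ supported on $S_0$, let $\mathcal C$ be the ring class group of $K$ of conductor $\mathfrak cp^\infty$. The places of $\Sigma$ give a map $\OO_p^\times\to\mathcal C$ with finite kernel and cokernel. We call the restriction to $\OO_p^\times$ of a character of $\mathcal C$ its \emph{weight}.

\begin{lemma}\label{dense}
For some $\mathfrak c$, there is a component $\mathfrak X=\mathrm{Spec}\,\mathbb I$ of $\mathrm{Spec}\,\OO_L[[\mathcal C]][1/p]$ with the following properties.
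\begin{itemize}
\item[(i)] For $\xi\in\mathfrak X$ and nonsplit $v\in S_0$, we have $\xi_v\neq\chi_v^{\pm1}$.
\item[(ii)] The characters $\xi$ of finite order with $L(\ff,\xi,1)\ne0$ are Zariski dense in $\mathfrak X$.
\end{itemize}
\end{lemma}

\begin{proof}
Since $d$ is even, there is a totally definite quaternion algebra $D\supset K$ that is split at all finite places. Transfer $\pi$ to $D^\times$, and identify $K_p^\times$ with the diagonal torus. Fix a pure tensor away from $p$ as follows. Outside $S_0$, it is fixed by the units of $K$. At each nonsplit $v\in S_0$, it is an eigenvector of $K_v^\times$ for a character other than $\chi_v^{\pm1}$; this is possible because $\pi_v$ has infinite dimension. As the vector at $p$ varies, we obtain forms $H$ whose restrictions to $\A_K^\times$ are functions on a fixed $\mathcal C$.

Every character occurring in these restrictions satisfies (i). It also satisfies $L(\ff,\xi,1)\ne0$, by \cite{Wal}. Since $\xi_v$ is constant on components for nonsplit $v$, it suffices to show that these characters are dense in some component.

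Suppose not. By Monsky's theorem \cite{Mon}, the torsion zeros of a nonzero power series lie in finitely many torsion translates of proper $\Z_p$-subtori. Hence there are nontrivial $\gamma_1,\dots,\gamma_r\in1+p\OO_p$ such that each character that occurs is trivial on some $\gamma_i$. So $\prod_i(\dd(\gamma_i^{p^j})-1)$ kills all the restrictions, for every $j$. Apply this to $\nn(p^{-j})H$, and observe that
\[\nn(p^{-j})^{-1}\dd(\gamma_i^{p^j})\nn(p^{-j})\longrightarrow\nn(\log\gamma_i).\]
It follows that, for large $j$, the form $H'=\prod_i(\nn(\log\gamma_i)-1)H$ vanishes at $t\,\nn(p^{-j})$ for all $t\in\A_K^\times$. It therefore vanishes on $t\,\nn(p^{-j}Y)$, where $Y\subset\OO_p^\times$ is an open subgroup such that $\dd(Y)$ fixes $H'$.

By strong approximation and the decay of matrix coefficients, these expanding unipotent pieces equidistribute, modulo $D_\infty^\times$, in the fibre of the reduced norm through $t$. So $H'$ vanishes where $\eta\circ\mathrm{nrd}=1$. As $\pi\not\cong\pi\otimes\eta$, this forces $H'=0$ for every choice of vector at $p$. But in the Kirillov model our operator is multiplication by the nonzero function $\prod_i(\psi(y\log\gamma_i)-1)$. This is a contradiction.
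\end{proof}

\head{A local lemma.} We identify representations with their Kirillov models, and write $J(\sigma)$ for the Jacquet module, with the action of $\dd(F_v^\times)$.

\begin{lemma}\label{tri}
Let $\sigma_1\otimes\sigma_2\to\sigma_3$ be a nonzero equivariant map, where the $\sigma_i$ are irreducible generic representations of $\GL_2(F_v)$. Let $\mu$ be a quotient character of $J(\sigma_3)$ that does not occur in $J(\sigma_1)\otimes J(\sigma_2)$. For $W_1$ of compact support, the composite $\sigma_1\otimes\sigma_2\to\mu$ is a fixed nonzero multiple of
\[\int W_1(y)W_2(-y)\mu^{-1}(y)\,d^\times y.\]
\end{lemma}

\begin{proof}
The $\nn(F_v)$-coinvariants of $\sigma_1\otimes\sigma_2$ are an extension of $J(\sigma_1)\otimes J(\sigma_2)$ by $C_c^\infty(F_v^\times)$. The image of $W_1\otimes W_2$ is the function $W_1(y)W_2(-y)$ in the latter space. The composite is nonzero, and by hypothesis it does not factor through the quotient.
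\end{proof}

\head{CM forms.} For $\xi\in\mathfrak X$, let $\vartheta_\xi$ be the nearly ordinary CM form which is new away from $p$, and whose normalized coefficient at $p$ is $y\mapsto\xi(y)1_{\OO_p}(y)$, with $y$ placed at $\Sigma$. These forms make up a family $\vartheta$ over $\mathbb I$. Its tame level $\mathcal U$ is constant and is maximal outside $S_0$. If $\xi$ has finite order, then $\vartheta_\xi\in\Theta(\xi)$ has weight one.

If $\xi$ has weight $\mathbf N\nu_0$ with $\nu_0$ of finite order, then it is the avatar of a unitary Hecke character, and $\vartheta_\xi\in\Theta(\xi)$ has weight three. Here, as usual, we regard a form of weight $l+2$ as a $p$-adic form of weight $l$ by multiplying its coefficients by the unit $N_{F/\Q}(y)|y|$.

\begin{lemma}\label{cm}
There are a set $S$ and a nonzero $s\in\mathbb I$ with the following property. If $\xi\in\mathfrak X$ has finite order and weight $\nu$, and $s(\xi)\ne0$, then $\vartheta_\xi$ is a linear combination of forms $\eo(h'_\nu E_0(\Psi))$.
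\end{lemma}

\begin{proof}
Let $\mathbf S$ be the module of nearly ordinary $\mathbb I$-adic cusp forms of level $\mathcal U$ and central character $\eta$. By Hida's control theorem \cite[Chapter 4]{Hi}, it is finite over $\mathbb I$. Moreover, its fibre at a point of weight $\mathbf N\nu_0$ is the corresponding space of classical nearly ordinary forms of weight three.

Such points are dense in $\mathfrak X$, and a uniformizer at a split place has infinite order in $\mathcal C$. So we can choose such a point $\xi_0$ with $\nu_0$ ramified at every $v\mid p$, and with $\xi_{0,v}\ne\chi_v^{\pm1}$ for all $v\in S_0$. Since $\xi_0$ has infinite order, this inequality also holds at a set of places of $K$ of density one. By Chebotarev's theorem, the operators $T_v$ at finitely many split places with this property separate $\vartheta_{\xi_0}$ from all other eigenforms in the fibre. Let $S$ be the union of these places with $S_0$.

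The coefficients of $h'_\nu$ are $\nu(ty)$ times bounded numbers independent of $\nu$. So $\nu\mapsto\eo(h'_\nu E_0(\Psi))$ is a measure with values in $p$-adic cusp forms, and defines a nearly ordinary family. The span of these families is stable under $\GL_2(F_S)$. Let $\mathbf W\subset\mathbf S$ be the $\mathbb I$-module generated by its members of level $\mathcal U$. It is stable under $T_v$ for $v\in S\setminus S_0$.

We claim that $\mathbf W$ has a nonzero $\Theta(\xi_0)$-component at $\xi_0$. Let $E_2$ be obtained from $E_0(\Psi)$ by multiplying the coefficients by $\mathbf N(ty)1_{\OO_p^\times}(ty)$. Its Whittaker function is in the Steinberg model at $S$, where it is arbitrary. It has Kirillov function $1_{\OO_p^\times}$ at $p$, and is spherical with parameters $q_v^{\pm1/2}$ elsewhere. So $E_2$ is a classical Eisenstein series of weight two, whose section lies in the Steinberg subrepresentation at $S$ and at $p$. If $t_1y$ is a unit and $(t_1+t_2)y\equiv0\bmod p^j$, then $\mathbf N(t_1y)\equiv\mathbf N(t_2y)\bmod p^j$, as $d$ is even. Therefore
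\[\eo(h'_{\mathbf N\nu_0}E_0(\Psi))=\eo(h'_{\nu_0}E_2).\]

We compute the projection to $\Theta(\xi_0)$ by unfolding against $E_2$. The global factor is a partial value at $1$ of $L(s,\chi\xi_0^{-1})L(s,\chi^{-1}\xi_0^{-1})$, which is finite and nonzero. At each place in $S$ or above $p$, the local trilinear form is nonzero on the Steinberg subrepresentation. For otherwise it would factor through the trivial quotient and give an isomorphism $\Theta(\chi)_v\cong\Theta(\xi_0)_v$. At $v\mid p$, we apply Lemma \ref{tri} to the ordinary exponent, which restricts to the ramified character $\nu_0$ on units. The integral is nonzero for $W_1=\nu_01_{\OO_v^\times}$ and $W_2=1_{\OO_v^\times}$. Since $\Theta(\xi_0)_S$ is irreducible, the new vector occurs among these projections. This proves the claim.

By Nakayama's lemma, $\mathbf S/\mathbf W$ vanishes at the maximal ideal of $\mathbb I[T_v:v\in S\setminus S_0]$ defined by $\vartheta_{\xi_0}$. So some element outside this ideal takes $\vartheta$ into $\mathbf W$. We let $s$ be its eigenvalue on $\vartheta$.
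\end{proof}

\begin{proof}[Proof of Proposition \ref{nv}]
Take $S$ and $s$ as in Lemma \ref{cm}, and suppose that the proposition fails for $S$. By Lemma \ref{dense}, there is a character $\xi\in\mathfrak X$ of finite order with $s(\xi)\ne0$ and $L(\ff,\xi,1)\ne0$, whose weight $\nu$ is ramified at every $v\mid p$. By Lemmas \ref{red} and \ref{cm},
\[\pr(h_{\nu^{-1}}\cdot\vartheta')=0\]
for all $h$ and all $\GL_2(F_S)$-translates $\vartheta'$ of $\vartheta_\xi$.

These products are classical. Since $L(\ff,\xi,1)\neq0$, the Rankin--Selberg formula shows that multiplication and projection give a map $\Theta(1)\otimes\Theta(\xi)\to\pi$ that is nonzero on vectors spherical outside $S$ and $p$. This map is a tensor product of local maps. At $v\mid p$, the exponent of $\pi_v$ attached to $\alpha_v$ is unramified, whereas all exponents of $J(\Theta(1)_v)\otimes J(\Theta(\xi)_v)$ are ramified. So Lemma \ref{tri} applies. Its integral is nonzero for $W_1=\nu^{-1}1_{\OO_v^\times}$ and $W_2=|\cdot|^{1/2}\xi1_{\OO_v}$. Hence $\pr(h_{\nu^{-1}}\vartheta')\ne0$ for some $h$ and $\vartheta'$, a contradiction.
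\end{proof}

This completes the proof of Theorem \ref{cong}, and hence of Theorems \ref{main} and \ref{ell}.

\end{document}
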